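\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsthm,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{claim*}{Claim}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbf{k}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Normalized Nash blowup in dimension three]{Normalized Nash blowup fails to reach\\ rational singularities in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Key words}: Resolution of singularities, Nash blowup, rational singularities, torus actions.}

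\begin{abstract}
Over every algebraically closed field we construct a normal threefold none of whose iterated normalized Nash blowups has rational singularities. In particular, the normalized Nash blowup conjecture is false in dimension three in every characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

Fix an algebraically closed field $\K$ and a $d$-dimensional variety $X\subseteq\K^n$. Sending a smooth point to its tangent space defines a rational map $X\dashrightarrow\operatorname{Grass}(d,n)$. The closure of its graph is the \emph{Nash blowup} of $X$, and the normalization of that closure is the \emph{normalized Nash blowup}. We write
$$X=X_0\longleftarrow X_1\longleftarrow X_2\longleftarrow\cdots$$
for the sequence of normalized Nash blowups. J.~G.~Semple and J.~Nash asked whether repeated Nash blowups resolve singularities \cite{Se54,Sp90}. The version with normalization, which asks whether some $X_i$ is smooth, goes back to G.~Gonz\'alez-Sprinberg \cite{GS77}.

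For surfaces in characteristic zero the answer is yes, and the proof has two parts. H.~Hironaka showed that some $X_i$ has only sandwiched singularities, that is, it locally admits a birational morphism to a smooth surface \cite{Hi83}. Such singularities are rational. M.~Spivakovsky then showed that the procedure resolves them \cite{Sp90}.

In dimension at least four the answer is no in every characteristic, by the theorem of F.~Castillo, D.~Duarte, M.~Leyton-\'Alvarez and A.~Liendo \cite{CDLL}; see also \cite{LPR}. The same authors found a non-normal threefold that is not resolved by Nash blowups without normalization \cite{CDLL3}. These papers leave the normalized question open in dimension three, where large computer searches among toric varieties found no counterexample \cite{ALPPT,CDLLc}. Moreover, their counterexamples to the normalized question are normal toric varieties, which already have rational singularities. So they do not decide whether Hironaka's part of the proof extends beyond surfaces.

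We show that this first part already breaks down for threefolds.

\begin{theorem*}
Let $\K$ be an algebraically closed field of any characteristic and let $d\geq3$. There is a normal affine variety $X$ of dimension $d$ over $\K$ such that, for every $i\geq0$:
\begin{enumerate}
\item[$(i)$] Every resolution $\pi\colon Y\to X_i$ has $R^1\pi_*\cO_Y\neq0$.
\item[$(ii)$] Some point of $X_i$ has no neighborhood that admits a birational morphism to a smooth variety.
\end{enumerate}
Thus no $X_i$ is smooth, and no $X_i$ has only rational or only sandwiched singularities.
\end{theorem*}

This gives a negative answer to problem (B) of \cite{CDLL}, and to the three-dimensional case of problem (C) for every prime, including $2$ and $3$. In characteristic zero the bound $d\geq3$ is optimal by \cite{Sp90}.

Our threefolds are finite covers of the ordinary double point $x_1x_4=x_2x_3$. They carry an action of a two-dimensional torus whose rational quotient is a curve $C$ of positive genus, and we prove that the map $X_i\dashrightarrow C$ never becomes a morphism. We do not compute the charts of $X_i$ exactly. We bound their coordinate rings from below by a few functions and from above by a family of valuations. We then show that the same bounds recur after three steps in characteristic zero, and after two steps in positive characteristic.

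The idea of obtaining an infinite sequence from a lattice automorphism is taken from \cite{CDLL}. Following the charts of successive Nash blowups by means of valuations is the method of \cite{GT14}. The graded rings and valuations of Section~\ref{sec:graded} are standard for torus actions of complexity one \cite{AH06,Ti08}, as is the obstruction to rational singularities coming from the genus \cite{LS13}.

The theorem does not address surfaces. It also does not decide the case of normal toric threefolds, since our examples are not toric.

\section{The Nash blowup of a graded threefold}\label{sec:graded}

We write $\N=\Z_{\geq0}$. Put $\gamma=2$ if $\operatorname{char}\K=2$, and $\gamma=1$ otherwise. The construction starts from the following data:
\begin{itemize}
\item a lattice $\Lambda$ of rank at least two, with a surjective homomorphism $\hgt\colon\Lambda\to\Z$ called the height;
\item elements $c,c'\in\Lambda$ with $\hgt(c)=N>0$ and $\hgt(c')=-N$;
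\item elements $\varphi_j\in\ker(\hgt)$ that form a basis of $\ker(\hgt)\otimes\Q$;
\item a homomorphism $\lambda\colon\Lambda\to\Z$ with $\lambda(\varphi_j)>0$ for all $j$.
\end{itemize}
Let $M=\Lambda\oplus\Z a$, and let $\ell(h)$ be the coefficient of $a$ in $h\in M$. Extend $\hgt$ and $\lambda$ to $M$ by $\hgt(a)=0$ and $\lambda(a)=1$, and put
$$H=\ker(\hgt)\cap\ker(\lambda)\subset M,\qquad g=a+c,\qquad e_j=\varphi_j-\lambda(\varphi_j)a\in H.$$
Then $(\lambda,\hgt)$ identifies $M/H$ with $\Z^2$, and the elements $a,g,e_j$ form a basis of $M_\Q$. Let
$$v=\lambda+\frac{\lambda(c')}{N}\hgt$$
be the linear form that vanishes on $H$ and has $v(a)=1$, $v(c')=0$.

\subsection*{The curve}

We need a curve on which the functions with few poles are spanned by monomials. For a non-constant function $t$ on a curve and a point $P$, put $t_P=t-t(P)$ if $t(P)\neq\infty$, and $t_P=1/t$ otherwise.

\begin{lemma}\label{lem:curve}
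Let $\rho_1,\dots,\rho_k\colon H\to\Z$ be non-zero linear forms such that the inequalities $\rho_i\geq0$ define $\Cone(e_j)$, and let $B>0$. There exist a smooth projective curve $C$ of positive genus, a separable map $t\colon C\to\mathbb P^1$ with polar divisor $\Pi$, a homomorphism $H\to\K(C)^*$, $h\mapsto\chi^h$, and reduced divisors $E_1,\dots,E_k$, disjoint from each other and from $\Pi$, such that:
\begin{enumerate}
\item[(a)] $\operatorname{div}\chi^h=\ell(h)\Pi+\sum_i\rho_i(h)E_i$ for $h\in H$.
\item[(b)] For integers $n_0,\dots,n_k\leq B$, the space $H^0(C,n_0\Pi+\sum_in_iE_i)$ is spanned by the $t^j\chi^h$ with $0\leq j\leq n_0+\ell(h)$ and $\rho_i(h)\geq-n_i$ for all $i$.
\item[(c)] $\ord_P(dt_P)\leq\gamma$ for all $P\in C$, and $\ord_P(dt_P)=0$ for $P\in\bigcup_iE_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $-\ell$ is positive on $\Cone(e_j)\setminus\{0\}$. So only finitely many $h\in H$ satisfy $\ell(h)\geq-B$ and $\rho_i(h)\geq-B$ for all $i$. Choose a prime $L$ that divides none of the forms $\rho_i$ and exceeds $\rho_i(h)+B$ for all these $h$ and all $i$.

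On $\widetilde H=H\oplus\Z^k$ put $\ell(h,\epsilon)=\ell(h)$ and $\rho_i^\pm(h,\epsilon)=\rho_i(h)\pm L\epsilon_i$. The $2k$ forms $\rho_i^\pm$ are primitive and define the facets of a full-dimensional pointed cone $\omega$. Grade
$$Q=\K[x_0,x_1][\omega\cap\widetilde H]$$
by giving $x_0,x_1$ degree one and the monomial with exponent $h$ degree $-\ell(h)$. This is a positively graded normal semigroup ring. The same holds for its quotient $Q_i^\pm$ by the prime ideal of the facet $\rho_i^\pm=0$. All these rings are Cohen--Macaulay \cite{Ho72}.

Let $Z=\operatorname{Proj}Q$ and $Z_i^\pm=\operatorname{Proj}Q_i^\pm$. Put $t=x_1/x_0$, and let $\chi^h$ denote the monomials dehomogenized by $x_0$. Outside the codimension two locus $x_0=x_1=0$, the variety $Z$ is covered by two copies of $\mathbb A^1\times\Spec\K[\omega\cap\widetilde H]$, with first coordinates $t$ and $1/t$.

Let $C\subset Z$ be cut out by $\dim Z-1$ general forms of a large and sufficiently divisible degree $n$. By Bertini's theorem, $C$ is a smooth irreducible curve. It avoids any given subset of codimension two, and it meets each $Z_i^\pm$ transversally in a non-empty set $E_i^\pm$. With $E_i=E_i^++E_i^-$ we get (a).

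The forms are a regular sequence in $Q$ and in each $Q_i^\pm$. The resulting quotient of $Q$ is Cohen--Macaulay of dimension two and smooth outside the vertex. It is therefore normal and equal to $\bigoplus_jH^0(C,j\Pi)$. In the same way the quotient of $Q_i^\pm$ is reduced. Hence, for $j<n$,
\begin{equation}\label{eq:low}
Q_j=H^0(C,j\Pi),\quad\text{and no non-zero element of $(Q_i^\pm)_j$ vanishes on all of $E_i^\pm$.}
\end{equation}
As $n$ grows, $\deg\Pi$ tends to infinity and $h^0(C,\Pi)$ stays fixed. So the genus is positive.

Let $\psi\neq0$ belong to the space in (b), and fix $h_0\in H$ with $\rho_i(h_0)\geq B$ for all $i$. Applying \eqref{eq:low} to $\psi\chi^{h_0}$, we write $\psi$ as a combination of monomials $t^j\chi^h$ with $h\in\widetilde H$ and $0\leq j\leq n_0+\ell(h)$. They belong to a finite set that does not depend on $n$. Take the terms on which $\rho_i^\pm$ is minimal. After multiplication by a suitable monomial, their sum is a non-zero element of $Q_i^\pm$ whose degree is bounded independently of $n$. By \eqref{eq:low}, for large $n$ this minimum equals $\ord_P\psi$ at some $P\in E_i^\pm$. Thus every exponent $(h,\epsilon)$ occurring in $\psi$ satisfies $\rho_i(h)-L|\epsilon_i|\geq-n_i$. The choice of $L$ forces $\epsilon=0$, which proves (b).

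For (c) we may assume that $Q_n$ generates $3$-jets on $Z$. Fix a smooth point $P$ of $Z$ outside $x_0=x_1=0$, and consider the tuples of forms that cut out a smooth germ of curve through $P$. Every $3$-jet of a smooth germ occurs, and $t$ is a smooth morphism at $P$. Write $t_P=t_1\zeta+t_2\zeta^2+t_3\zeta^3+\cdots$ in a parameter $\zeta$ of the germ. Then $t_1=0$ is a condition of codimension one on the tuple. The condition $\ord_P(dt_P)>\gamma$ has codimension two: it reads $t_1=t_3=0$ in characteristic $2$, and $t_1=t_2=0$ otherwise. By counting dimensions, a general $C$ has no point satisfying the second condition, and no point on a divisor $Z_i^\pm$ satisfying the first.
\end{proof}

\subsection*{Models and valuations}

Take a curve as in Lemma~\ref{lem:curve}. The forms $\rho_i$ and the number $B$ will be chosen in Lemma~\ref{lem:small}. Let $\cR$ be the quotient of the group algebra $\K(C)[M]$ that identifies each monomial $\chi^h$, $h\in H$, with the function of the same name. It is a Laurent polynomial ring in two variables over $\K(C)$, graded by $M/H$. Let $K$ be its fraction field. For $h\in M$ with $\ell(h)\geq0$ put
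$$V_h=\big\langle\chi^h,\ t\chi^h,\ \dots,\ t^{\ell(h)}\chi^h\big\rangle_\K\subset\cR.$$
The product $V_hV_{h'}$ spans $V_{h+h'}$. A \emph{model} is a finitely generated normal graded $\K$-subalgebra of $\cR$ with fraction field $K$. Its spectrum is a normal affine threefold.

\begin{lemma}\label{lem:sat}
If a model $A$ contains $V_{h_1},\dots,V_{h_r}$, then it contains $V_h$ for every $h\in M\cap\Cone(h_i,e_j)$ with $\ell(h)\geq0$.
\end{lemma}

\begin{proof}
Write $nh=h'+e$ with $n>0$, $h'\in\sum\N h_i$ and $e\in\sum\N e_j$. For $f\in V_h$ we have $f^n=\chi^{h'}\psi$ with $\psi\in H^0(C,\ell(h')\Pi)$. The $i$-th coefficient of the characteristic polynomial of $\psi$ over $\K(t)$ is a polynomial of degree at most $i\ell(h')$. So $f^n$ satisfies a monic equation with coefficients in the spaces $V_{ih'}\subset A$.
\end{proof}

Put $\rho_P=\rho_i$ if $P\in E_i$, and $\rho_P=0$ for the other points of $C$. A \emph{pair} $(w,s)$ consists of a linear form $w\colon M\to\R$ and a real number $s\geq0$. Whenever $w|_H=s\rho_P$, we set
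$$\nu_{w,s,P}(\psi\chi^h)=w(h)+s\big(\ord_P\psi+\ell(h)\operatorname{mult}_P\Pi\big),\qquad\psi\in\K(C)^*,\ h\in M.$$
This is well defined by Lemma~\ref{lem:curve}(a). Taking the minimum over homogeneous components extends it to a valuation of $K$, which is at least $w(h)$ on $V_h$. For a homogeneous $f=\psi\chi^h$ we write $v(f)=v(h)$ and $\hgt(f)=\hgt(h)$. Then
\begin{equation}\label{eq:shift}
\nu_{w,s,P}(f)=\nu_{w-\theta v,s,P}(f)+\theta v(f)\qquad(\theta\in\R).
\end{equation}

A model is \emph{bounded} by a set $W$ of pairs if all the valuations $\nu_{w,s,P}$ with $(w,s)\in W$ are non-negative on it. Sets of pairs will always be understood to be closed under positive multiples.

A \emph{stage} is a triple $(W,\Theta,T)$. Here $W$ is a set of pairs, $\Theta$ is a finite set of rational linear forms on $M$ that are non-negative on all $e_j$, and $T>0$. We require:
\begin{enumerate}
\item[(S1)] $(v,T)\in W$.
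\item[(S2)] $W$ contains all pairs $(w,s)$ close enough to $(v,0)$ with $w(e_j)\geq0$ for all $j$.
\item[(S3)] If $w\in\Theta$, then $(w,s)\in W$ for all small $s\geq0$.
\end{enumerate}
We call $h\in M$ \emph{small} for the stage if $\ell(h)\geq0$, $v(h)<T$, and $w(h)\geq0$ for all $w\in\Theta$. Neither notion involves the curve.

\begin{lemma}\label{lem:small}
Given finitely many stages, the curve can be chosen so that the following holds for each of them. If a model $A$ is bounded by $W$, then every homogeneous $f\in A$ with $v(f)<T$ lies in the sum of the spaces $V_h$ with $h$ small.
\end{lemma}

\begin{proof}
Let the $\rho_i$ be positive integral multiples of the forms dual to the $e_j$ and of the non-zero restrictions $w|_H$, where $w$ runs over all the sets $\Theta$.

By (S2), the degree of $f$ is non-negative on a fixed neighborhood of $v$ in the dual plane of $M/H$. Since $v(f)<T$, this leaves finitely many degrees. For each of them fix a representative $h_0\in M$, and write $f=\psi\chi^{h_0}$.

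If $P\notin\bigcup E_i$, then $\nu_{v,T,P}(f)\geq0$ by (S1). So the integer $\ord_P\psi+\ell(h_0)\operatorname{mult}_P\Pi$ is greater than $-1$, hence non-negative. For each $i$, fix a non-empty finite set of pairs $(w,s)\in W$ with $s>0$ and $w|_H=s\rho_i$. Such pairs exist by (S2). By (S3), if the multiples defining the $\rho_i$ are large, we can arrange that every $w\in\Theta$ with $w|_H\neq0$ occurs in one of these sets. Let $n_i$ be the minimum of $\lfloor w(h_0)/s\rfloor$ over the $i$-th set. Then
$$\psi\in H^0\Big(C,\ \ell(h_0)\Pi+\sum_in_iE_i\Big).$$
The finitely many integers $\ell(h_0),n_i$ depend neither on $A$ nor on $C$, so we may take $B$ larger than all of them. By Lemma~\ref{lem:curve}(b), $f$ is a sum of elements of spaces $V_{h_0+h}$ with $h\in H$ and $\rho_i(h)\geq-n_i$. These inequalities give $w(h_0+h)\geq0$ for all $w\in\Theta$ with $w|_H\neq0$. If $w\in\Theta$ vanishes on $H$, the same inequality follows from $(w,0)\in W$.
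\end{proof}

\subsection*{Charts}

Let $A$ be a model containing $V_a$ and $V_b$, where $b\in\Lambda$ and $\hgt(b)\neq0$ in $\K$. Put
$$x=\chi^a,\qquad y=t\chi^a,\qquad z=\chi^b.$$
These form a separating transcendence basis of $K$, because $t$ is separable and $[K:\K(C)(x,z)]=|\hgt(b)|$. Embed $\Spec A$ by generators that include $x,y,z$. On the open set of the Grassmannian where the Pl\"ucker coordinate of $x,y,z$ is non-zero, the Gauss map is given by the partial derivatives of the other generators. Let $A_b$ be the normalization of
$$A[\partial_xA,\ \partial_yA,\ \partial_zA].$$
Then $A_b$ is a model, and $\Spec A_b$ is an open subset of the normalized Nash blowup of $\Spec A$.

\begin{lemma}\label{lem:der}
Let $f\in\cR$ be homogeneous, let $\nu=\nu_{w,s,P}$, and let $\partial\in\{\partial_x,\partial_y\}$. Then
$$\partial_zf=\frac{\hgt(f)}{\hgt(b)}\cdot\frac fz\qquad\text{and}\qquad\nu(\partial f)\geq\nu(f)-w(a)-(\gamma+1)s.$$
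If $f\in V_h$, then $\nu(\partial f)\geq w(h)-w(a)-\gamma s$.
\end{lemma}

\begin{proof}
After a linear change of $x,y$ we may assume that $\nu(x)=w(a)$ and $y/x=t_P$. With $n=\hgt(b)$ we can write $f^n=x^\alpha z^{\hgt(f)}\psi$, where $\alpha\in\Z$ and $\psi\in\K(C)^*$. This gives the formula for $\partial_zf$, as well as
$$\partial_yf=\frac f{nx}\cdot\frac{d\psi}{\psi\,dt_P},\qquad\partial_xf=\frac{\alpha f}{nx}-t_P\,\partial_yf.$$
By Lemma~\ref{lem:curve}(c), the function $d\psi/(\psi\,dt_P)$ has order at least $-1-\gamma$ at $P$. The first inequality follows.

If $f=\chi^h$ with $h\in\Lambda$, this order is at least $-\gamma$. Indeed, either $P\in\bigcup E_i$ and $\ord_P(dt_P)=0$, or else $\ord_P\psi=0$. Every element of a space $V_h$ is such a monomial times a form of degree $\ell(h)$ in $x,y$, so the Leibniz rule gives the last inequality.
\end{proof}

The formula for $\partial_z$ gives a lower bound for the chart:
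\begin{equation}\label{eq:lower}
V_h\subset A\ \text{ and }\ \hgt(h)\neq0\text{ in }\K\quad\Longrightarrow\quad V_{h-b}\subset A_b.
\end{equation}
The next lemma gives an upper bound.

\begin{lemma}\label{lem:step}
Let $(W,\Theta,T)$ be one of the stages in Lemma~\ref{lem:small}, and suppose that $A$ is bounded by $W$. Then $A_b$ is bounded by every pair $(w,s)$ that satisfies the following two conditions.
\begin{enumerate}
\item[(P1)] For some $\theta>0$ we have $(w-\theta v,s)\in W$ and $\theta T\geq\max\{w(b),\ w(a)+(\gamma+1)s\}$.
\item[(P2)] Every small $h\notin\N a+\N b$ satisfies $w(h)\geq w(a)+\gamma s$. If $\hgt(h)\neq0$ in $\K$, it also satisfies $w(h)\geq w(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu=\nu_{w,s,P}$ and let $f\in A$ be homogeneous. By \eqref{eq:shift} and (P1) we have $\nu(f)\geq\theta v(f)\geq0$. If $v(f)\geq T$, then $\nu$ is non-negative on the three partial derivatives of $f$, by (P1) and Lemma~\ref{lem:der}.

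If $v(f)<T$, then $f$ is a sum of elements of spaces $V_h$ with $h$ small. For $h\in\N a+\N b$, the derivatives of $V_h$ lie in $\K[x,y,z]\subset A$. For the other $h$, they have non-negative value by (P2) and Lemma~\ref{lem:der}. Since valuation rings are integrally closed, $\nu\geq0$ on $A_b$.
\end{proof}

\section{Proof of the Theorem}

We begin by explaining why it is enough to keep the models bounded.

\begin{lemma}\label{lem:irr}
Let $A$ be a model bounded by the set $W$ of a stage. Let $\Gamma$ be the normalization of the closure of the graph of $\Spec A\dashrightarrow C$. Then $H^1(\Gamma,\cO_\Gamma)\neq0$.
\end{lemma}

\begin{proof}
Let $\tau\colon\Gamma\to C$ be the projection. Over an affine open set $C'\subset C$, the ring of sections of $\tau_*\cO_\Gamma$ is the normalization of $A\cdot\cO_C(C')$, a graded subring of $\cR$. By (S2), for each $P\in C'$ some valuation $\nu_{w,s,P}$ with $s>0$ is non-negative on this ring. Its restriction to $\K(C)$ is $s\ord_P$, so the part of degree zero is $\cO_C(C')$. Thus $\cO_C$ is a direct summand of $\tau_*\cO_\Gamma$. By the Leray spectral sequence, $H^1(\Gamma,\cO_\Gamma)$ contains $H^1(C,\cO_C)\neq0$.
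\end{proof}

Suppose that $X$ is a threefold such that every $X_i$ has an open subset $\Spec A$ as in the lemma. A rational map from a smooth variety to a curve of positive genus is a morphism. So, over $\Spec A$, every resolution of $X_i$ factors through $\Gamma$. As $\Gamma$ is normal, $H^1(\Gamma,\cO_\Gamma)$ injects into the first cohomology of that resolution, which gives $(i)$. If $(ii)$ failed, the map $X_i\dashrightarrow C$ would be a morphism. Then $\Gamma=\Spec A$ would be affine, contrary to the lemma.

The $i$-th normalized Nash blowup of $X\times\mathbb A^{d-3}$ is $X_i\times\mathbb A^{d-3}$ \cite[Lemma~1]{CDLL}, and the same argument applies to $\Gamma\times\mathbb A^{d-3}$. It therefore suffices to construct such a threefold.

\subsection*{The initial stage}

In both constructions below, $\lambda$ depends on a large integer $m$, and $v(g)$ tends to infinity with $m$. The data $\Lambda,\hgt,c,c',\varphi_j$ do not depend on $m$, and $O(1)$ denotes a quantity bounded independently of $m$. We first fix $m$, which determines the stages. Only then do we choose the curve, by Lemma~\ref{lem:small}.

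Let $D$ be a common denominator for the coordinates of the elements of $\Lambda$ in the basis $c,\varphi_j$, and put $J=64ND$. Let $W_0$ be the set of pairs with
$$0\leq w(a)\leq\tfrac32w(g),\qquad0\leq w(e_j)\leq Jw(g),\qquad s\leq Jw(g).$$
Denote by $a^*,g^*,e_j^*$ the basis dual to $a,g,e_j$, and put
$$\Theta_0=\{g^*,\ 3a^*+2g^*\}\cup\{v+Jv(g)e_j^*\}_j,\qquad T_0=Jv(g)/D.$$
This is a stage. Every $h$ that is small for it satisfies
\begin{equation}\label{eq:small0}
h=\ell a+\beta c+\sum_j\alpha_j\varphi_j\quad\text{with }\ell,\beta,\alpha_j\geq0,\qquad\text{and}\qquad h\neq c.
\end{equation}
Indeed, $g^*(h)=\beta$ and $(3a^*+2g^*)(c)=-1$, while $v(h)+Jv(g)\alpha_j\geq0$ gives $\alpha_j>-1/D$.

Call a model \emph{admissible} if it contains $V_a$ and $V_g$ and is bounded by $W_0$. The integral closure of $\K[V_a,V_g]$ in $K$ is admissible, and we let $X$ be its spectrum.

Each construction comes with an integer $\kappa\in\{1,2\}$ such that
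\begin{equation}\label{eq:close}
c-\big(1+\kappa\lambda(c)\big)c'\in N\Lambda.
\end{equation}
Put $a'=a-\kappa c'$ and $g'=a'+c'$. Let $U$ be the endomorphism of $M_\Q$ that fixes $H$ and has $U(a)=a'$, $U(c)=c'$. It sends $g$ to $g'$ and preserves $\ell$.

We check that $U$ is an automorphism of $M$. The group $M$ is generated by $H$, by $a$, and by one element $h\in\Lambda$ of height one. We have $Nh\equiv c+\lambda(Nh-c)a$ modulo $H$, so
$$N\big(U(h)-h\big)=c'-c-\kappa\lambda(Nh-c)c'.$$
This lies in $N\Lambda$ by \eqref{eq:close}, whence $U(M)\subseteq M$. On $M/H$ the determinant of $U$ is $\hgt(c')/\hgt(c)=-1$, so $U(M)=M$.

It follows that $\chi^h\mapsto\chi^{U(h)}$ is a $\K(C)$-automorphism of $\cR$ that carries $V_h$ to $V_{U(h)}$. Let
$$W'=\{(w,s)\mid(w\circ U,s)\in W_0\}.$$

\begin{claim*}
Starting from any admissible model, there is a non-empty finite sequence of charts whose last model contains $V_{a'}$ and $V_{g'}$ and is bounded by $W'$. Each intermediate model is bounded by the set of pairs of a stage.
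\end{claim*}

By means of $U$, the last model is isomorphic to an admissible one. The claim can therefore be applied again and again, and it implies the theorem.

For the last step of each sequence we need a description of $W'$. Let $(w,s)\in W'$ be non-zero, so that $w(g')>0$. Since $a=\kappa g'-(\kappa-1)a'$, we have $w(a)\geq w(g')/2$, and we may scale to $w(a)=1$. Then $w(a')$, $w(g')$, $w(e_j)$ and $s$ are $O(1)$. Hence $w-v$ is bounded on $c'$ and on the $\varphi_j$, which form a basis of $\Lambda_\Q$. Thus
\begin{equation}\label{eq:near}
w(a')\geq0,\quad w(e_j)\geq0,\quad s=O(1),\quad w(h)=v(h)+O(1)\ \text{ for each fixed }h\in\Lambda.
\end{equation}

We now prove the claim.

\subsection*{Characteristic zero}

Let $\Lambda=\Z r\oplus\Z q$. The elements that we use and their heights are
$$\begin{array}{c|ccccccc}
h&r&q&\varphi=3r+q&u=2r+q&b=r+q&c=r+2q&c'=2r-q\\ \hline
\hgt(h)&-1&3&0&1&2&5&-5
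\end{array}$$
There is a single $\varphi_j$, namely $\varphi$, and we write $e$ for the corresponding $e_j$. We have $N=D=5$, $J=1600$ and $\gamma=1$. Take $\kappa=1$, $\lambda(r)=0$ and $\lambda(q)=m$, with $m\equiv1\pmod5$. Then $\lambda(c)\equiv2\pmod5$ and $c-3c'=5(q-r)$, so \eqref{eq:close} holds. With $R=m/5$ we have
$$v(r)=R,\qquad v(q)=2R,\qquad e=\varphi-5Ra,\qquad a'=a+q-2r,\qquad g'=a.$$

Let $A$ be admissible. Since $5b=\varphi+2c$ and $5u=3\varphi+c$, both $b$ and $u$ lie in $\Cone(a,g,e)$. So $V_b,V_u\subset A$ by Lemma~\ref{lem:sat}. Using \eqref{eq:lower} we obtain three successive charts
$$A^1=A_b\supset V_r,\,V_{a+q},\qquad A^2=(A^1)_r\supset V_{a+q-r},\qquad A^3=(A^2)_r\supset V_{a'},\,V_{g'}.$$
It remains to bound them. In the sets defined below we normalize $w(a)=1$.

\smallskip\noindent\emph{First step.}
Let $W_1$ be the set of pairs with
$$w(r)\geq0,\qquad w(q)\geq-1,\qquad5R\leq w(\varphi)\leq30R,\qquad s\leq\min\{w(u),w(c)\}-1.$$
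For these pairs, the identities $3b=\varphi+2q$ and $c=b+q$ give
\begin{equation}\label{eq:order}
30R\geq w(\varphi)\geq w(u)\geq w(b)\geq(5R-2)/3,\qquad w(c)\geq w(b)-1.
\end{equation}
We apply Lemma~\ref{lem:step} with $\theta=1/6$. The form $w-\theta v$ equals $5/6$ on $a$, is at least $(5R-5)/6$ on $g$, and takes a value in $[0,25R]$ on $e$. Also $s\leq30R$ and $\theta T_0\geq JR/6>61R$. So (P1) holds.

The semigroup $\Lambda\cap\Cone(\varphi,c)$ is generated by $\varphi,u,b,c$, because any two consecutive ones form a basis of $\Lambda$. By \eqref{eq:small0}, a small $h\notin\N a+\N b$ is a sum of copies of $a,\varphi,u,b,c$ in which one of $\varphi,u,c$ occurs, and $h\neq c$. By \eqref{eq:order} we get $w(h)\geq\min\{w(u),w(c)\}\geq1+s$ and $w(h)\geq w(b)$. This is (P2), so $A^1$ is bounded by $W_1$.

Let $T_1=4R-1$, and let $\Theta_1$ consist of the three forms with
$$\big(w(r),w(q)\big)=(5R,2R),\quad(R,6R),\quad(2R,-1).$$
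Then $(W_1,\Theta_1,T_1)$ is a stage. On $h=\ell a+ir+jq$ the first two forms take the values $v(h)+4Ri$ and $v(h)+4Rj$, and the third form is negative on $q$. Hence every small $h$ satisfies
\begin{equation}\label{eq:small1}
h\in\N a+\N r+\N q,\qquad h\neq q.
\end{equation}

\smallskip\noindent\emph{Second step.}
Let $W_2$ consist of $(v,1.1R)$ and of the pairs with
$$w(\varphi)\geq5R,\qquad0.9R\leq w(r)\leq2.2R,\qquad w(r)-1\leq w(q)\leq4R,\qquad s\leq0.1R.$$
For all of them, $5R\leq w(\varphi)\leq4w(q)+3$ gives $w(q)\geq1.2R$. Take $\theta=3/5$. The pair $(w-\theta v,s)$ is a multiple of $(w^*,5s/2)$, where $w^*=(5w-3v)/2$. We have
$$w^*(a)=1,\qquad w^*(r)\geq0,\qquad w^*(q)\geq0,\qquad5R\leq w^*(\varphi)\leq19R.$$
Moreover, either $5s/2\leq R/4$, or $w^*=v$ and $5s/2=2.75R$. So this pair lies in $W_1$. Since $\theta T_1=2.4R-0.6\geq2.2R+1$, condition (P1) holds.

By \eqref{eq:small1}, a small $h\notin\N a+\N r$ has $w(h)\geq w(q)+1\geq\max\{w(r),1+s\}$. This is (P2), so $A^2$ is bounded by $W_2$.

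Let $T_2=1.1R$, and let $\Theta_2$ consist of the three forms with
$$\big(w(r),w(q)\big)=(2.2R,3.2R),\quad(R,3.2R),\quad(2R,2R-1).$$
Then $(W_2,\Theta_2,T_2)$ is a stage. On $h=\ell a+ir+j(q-r)$ the first two forms take the values $v(h)+1.2Ri$ and $v(h)+1.2Rj$, and the third form is negative on $q-r$. Hence every small $h$ satisfies
\begin{equation}\label{eq:small2}
h\in\N a+\N r+\N(q-r),\qquad h\neq q-r.
\end{equation}

\smallskip\noindent\emph{Third step.}
Let $(w,s)\in W'$ with $w(a)=1$, and take $\theta=0.95$. By \eqref{eq:near}, the form $20(w-\theta v)$ equals $1$ on $a$, is non-negative on $e$, and differs from $v$ by $O(1)$ on $r$ and $q$. Thus $(w-\theta v,s)\in W_2$ for large $m$. Also $\theta T_2=1.045R$ exceeds both $w(r)=R+O(1)$ and $1+2s$. So (P1) holds.

By \eqref{eq:small2}, a small $h\notin\N a+\N r$ has
$$w(h)\geq w(a+q-r)=w(a')+w(r)\geq w(r)\geq1+s.$$
This is (P2), so $A^3$ is bounded by $W'$. The claim is proved in characteristic zero.

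\subsection*{Characteristic $p>0$}

Put $N=7p-1$ and $\mu=8pN$. Let $\Lambda_0$ be the lattice with basis $b,q,r_1,\dots,r_\mu$. In $\Lambda_0\otimes\Q$ define
$$c=b+2q,\qquad b'=\frac1p\sum_{i=1}^\mu r_i,\qquad c'=\frac{b'-q}2,\qquad
\xi=\frac{c+c'}N=\frac1N\Big(b+\frac32q+\frac1{2p}\sum_{i=1}^\mu r_i\Big).$$
Let $\Lambda=\Lambda_0+\Z\xi$. It contains $c'$ and $b'$, and the elements $\xi,c',q,r_2,\dots,r_\mu$ form a basis of it. Define the height by
$$\hgt(b)=p+1,\qquad\hgt(q)=3p-1,\qquad\hgt(r_i)=\begin{cases}-p&\text{if }i\leq11p-1,\\0&\text{otherwise.}\end{cases}$$
Then $\hgt(c)=N$, $\hgt(b')=1-11p$, $\hgt(c')=-N$ and $\hgt(\xi)=0$. Put $u_0=b$, and $u_i=b+r_i$ for $i\geq1$. Each $u_i$ has height $1$ or $p+1$. Finally, let
$$\varphi_i=Nu_i-\hgt(u_i)c\qquad(0\leq i\leq\mu).$$
We choose $D$ so that it is also a common denominator for the coordinates of $\Lambda$ in the basis $b,q,r_i$.

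Let $\delta(h)$ be the coefficient of $b$ when $h\in M$ is written in the basis $a,b,q,r_i$. Then $\delta(c)=1$ and $N/2<\delta(\varphi_i)<N$. Fix a rational number $\eta\in(0,1/10]$ such that every linear form $w$ with $|w(q)|,|w(r_i)|\leq\eta w(b)$ satisfies
\begin{equation}\label{eq:eta}
\tfrac34\,\delta(h)w(b)\leq w(h)\leq\tfrac54\,\delta(h)w(b)\qquad\text{for }h\in\{c,\varphi_0,\dots,\varphi_\mu\}.
\end{equation}
Take $\kappa=2$ and, for an integer $\Delta$ to be chosen, define $\lambda$ by
$$\lambda(\xi)=\Delta m,\qquad\lambda(c')=1,\qquad\lambda(q)=\mu m,\qquad\lambda(r_i)=pm\quad(i\geq2).$$
Then $\lambda(c)\equiv-1\pmod N$ and $c+c'=N\xi$, so \eqref{eq:close} holds. We have $a'=a+q-b'$, $g'=(a+a')/2$, and
$$v(q)=v(b')=\mu m+O(1),\qquad v(r_i)=pm+O(1),\qquad v(b)=(N\Delta-2\mu)m+O(1).$$
Put $T_1=\eta v(b)/(4D)$, and fix $\Delta$ so large that for all large $m$
\begin{equation}\label{eq:tiny}
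0<v(r_i)\leq v(q)\leq T_1/4.
\end{equation}
In particular \eqref{eq:eta} applies to $v$. So $\lambda(\varphi_i)=v(\varphi_i)$ is positive and tends to infinity with $m$.

Let $A$ be admissible. Each $u_i$ lies in $\Cone(a,g,e_i)$, so $V_{u_i}\subset A$ by Lemma~\ref{lem:sat}. The heights of $u_i$, $g$, $q$ and $b'$ are prime to $p$. By \eqref{eq:lower}, the chart $A^1=A_b$ contains all $V_{r_i}$ and $V_{a+2q}$. By Lemma~\ref{lem:sat} it then contains $V_{b'}$ and $V_{a+q}$. For the same two reasons, the chart $A^2=(A^1)_{b'}$ contains $V_{a'}$ and $V_{g'}$. It remains to bound $A^1$ and $A^2$. We again normalize $w(a)=1$.

\smallskip\noindent\emph{First step.}
Let $h\notin\N a$ be small for the initial stage. We show that
\begin{equation}\label{eq:list}
\delta(h)\geq2\qquad\text{or}\qquad h\in\N a+\{b,\ b+q,\ g,\ u_1,\dots,u_\mu\}.
\end{equation}
Write $h$ as in \eqref{eq:small0}. For $i\geq1$ the coefficient of $r_i$ in $h$ is $N\alpha_i\geq0$. Moreover $\delta(h)>\frac12\sum_{i\geq1}N\alpha_i$.

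If $h-\ell a\notin\Lambda_0$, the formula for $\xi$ shows that $N\alpha_i\geq1/(2pN)$ for all $i\geq1$. Hence $\delta(h)\geq\mu/(4pN)=2$. Now suppose that $h-\ell a\in\Lambda_0$ and $\delta(h)<2$. Then $\delta(h)=1$ and $\sum_{i\geq1}N\alpha_i\leq1$, so $h=\ell a+u_i+jq$ for some $i\geq0$ and $j\in\Z$. Since $\hgt(h)=N\beta\geq0$ and $\hgt(q)>\hgt(u_i)$, we have $j\geq0$. Since $q=(c-u_0)/2$, the inequality $\alpha_0\geq0$ gives $j\leq2$ if $i=0$, and $j=0$ otherwise. Together with $h\neq c$, this proves \eqref{eq:list}.

Let $W_1$ be the set of pairs with $w(e_i)\geq0$ for all $i$ and
$$\tfrac12v(b)\leq w(b)\leq2v(b),\qquad-\tfrac12\leq w(q)\leq\eta w(b),\qquad0\leq w(r_i)\leq\eta w(b),\qquad s\leq\eta w(b).$$
We apply Lemma~\ref{lem:step} with $\theta=1/4$. The form $w-\theta v$ equals $3/4$ on $a$. By \eqref{eq:eta}, it is at least $v(b)/16$ on $g$ and takes values in $[0,3Nv(b)]$ on the $e_i$. Also $s\leq v(b)$ and $\theta T_0\geq16Nv(b)$. So (P1) holds.

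If $\delta(h)\geq2$, then $w(h)\geq\frac32w(b)$ by \eqref{eq:small0} and \eqref{eq:eta}. We also have $w(u_i)\geq w(b)$ and $w(g)\geq w(b)$. The remaining element $b+q$ has height $4p$, which is zero in $\K$. Finally, every $h$ in \eqref{eq:list} satisfies $w(h)\geq w(b)-\frac12\geq1+\gamma s$. This is (P2), so $A^1$ is bounded by $W_1$.

Let $\Theta_1$ consist of the forms with
$$w(b)=2v(b),\qquad w(q)\in\{-\tfrac12,\ 2\eta v(b)\},\qquad w(r_i)\in\{0,\ 2\eta v(b)\}.$$
They satisfy $w(e_i)=w(\varphi_i)-v(\varphi_i)\geq0$ by \eqref{eq:eta}. In view of \eqref{eq:tiny}, the triple $(W_1,\Theta_1,T_1)$ is a stage.

Let $h=\ell a+\delta b+j_0q+\sum_{i\geq1}j_ir_i$ be small for this stage. Let $\sigma$ be the sum of the absolute values of the negative numbers among $j_0,\dots,j_\mu$. Since $h$ is non-negative on the convex hull of $\Theta_1$, we have $\ell/2+\delta v(b)\geq\sigma\eta v(b)$. With \eqref{eq:tiny} this gives
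$$T_1>v(h)\geq\ell+\delta v(b)-\tfrac14\sigma\eta v(b)\geq\tfrac12\ell+\tfrac34\sigma\eta v(b).$$
Thus $\sigma<1/D$, so $\sigma=0$. It follows that $-T_1<-\ell/2\leq\delta v(b)\leq v(h)<T_1$. Thus $|\delta|<1/D$, so $\delta=0$. The form with $w(q)=-\frac12$ and all $w(r_i)=0$ now gives $\ell\geq j_0/2$. By the formula for $\xi$, we conclude that for some integer $k$ with $0\leq k<2p$
\begin{equation}\label{eq:smallp}
h\in k\,\frac{q+b'}2+\N a+\N q+\sum_i\N r_i,\qquad\text{and}\qquad\ell\geq1\ \text{ if }j_0>0.
\end{equation}

\smallskip\noindent\emph{Second step.}
Let $(w,s)\in W'$ with $w(a)=1$, and take $\theta=1/2$. By \eqref{eq:near} and \eqref{eq:tiny}, the pair $(2w-v,2s)$ lies in $W_1$ for large $m$. Also $\theta T_1\geq2v(b')$ exceeds both $w(b')$ and $1+(\gamma+1)s$. So (P1) holds.

The values $w(q)$ and $w(r_i)$ tend to infinity with $m$, while $s=O(1)$. Hence every $h\notin\N a$ as in \eqref{eq:smallp} has $w(h)\geq1+\gamma s$. Suppose in addition that $p\nmid\hgt(h)$. If $k\geq2$, then $w(h)\geq w(b')$. If $k\leq1$, note that the heights of $a$, of the $r_i$ and of $(q+b')/2$ are divisible by $p$, the last one being $-4p$. So the summand from $\N q$ in \eqref{eq:smallp} is non-zero. Then $\ell\geq1$, and
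$$w(h)\geq w(a+q)=w(a')+w(b')\geq w(b').$$
This is (P2), so $A^2$ is bounded by $W'$. The claim is proved in every characteristic, and the theorem follows. \qed

\section{Remarks on the construction}

No computer was used to find or to check the examples. The following informal comments explain the choices and are not part of the proof.

On the monomials that matter, a chart subtracts $b$ from every exponent of non-zero height. Along the sequence, $g$ is reduced to $a'$, and the pencil $V_{a'}$ takes over the role of $V_a$. Seen from $W'$, all the earlier generators other than the pencils become larger by a factor of order $m$. This is the content of \eqref{eq:near}. It allows us to ignore the complicated functions created by differentiation and normalization, since each step brings them closer only by a bounded factor.

For the process to repeat, $\hgt(a')$ must be at least $\hgt(g)$, although the first step can only lower the height. In characteristic zero the loss is recovered by subtracting the same element of negative height twice, so that the heights are $5,3,4,5$. The second subtraction is possible only if normalization has not produced a smaller function in the meantime, and Lemma~\ref{lem:curve} prevents this. These heights are not all invertible in small characteristic. In characteristic $p$ we use instead that $\partial_z$ kills the monomials whose height is divisible by $p$. The $r_i$ then do not interfere, while normalization produces from them the element $b'$, whose height is very negative.

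We do not assert that a chart of some $X_i$ with $i>0$ is isomorphic to $X$. What recurs is admissibility, and this is all that the theorem requires.

\end{document}
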